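\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Vol}{Vol}

\title{Sharp exploration of convex functions, and bandit convex optimization
on every body and at every horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
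For every convex body in $\R^n$ and every horizon $T$, we show that the minimax
pseudo-regret of bandit convex optimization against adaptive adversaries is
\[
\min\Big\{T,\ \sqrt n\,T^{3/4},\ n^{3/2}\sqrt{T\log(2+T/n^4)}\Big\}
\]
up to universal constants. We also sharpen the exploration theorem of Bubeck and
Eldan: the separation becomes the optimal $1/n$, and the dependence on the number
of scales disappears.
\end{abstract}

\section{Introduction}

Where should one evaluate a convex function $g$ to distinguish it from a known convex
$f\ge0$, given only that $g$ dips below $-\eps$? For Lipschitz functions, Bubeck and
Eldan \cite{BE} found a distribution, independent of $g$, under which the relative
difference between $f$ and $g$ is at least of order $n^{-7.5}$ with probability of
order $n^{-3}$, up to a factor $\log(1+n/\eps)$ in each. Our first result has no
logarithm and no Lipschitz assumption. Throughout, $c$ and $C$ are positive universal
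constants that may vary from line to line, and $c_s,C_s$ depend on $s$ only.

\begin{theorem}\label{th:explore}
Let $s\in(1,2]$ and $\eps>0$. Let $f\ge0$ be continuous and convex on a convex body
$\cK\subset\R^n$. There is a probability measure $\mu$ on $\cK$ such that every
continuous convex $g$ with $\min_\cK g<-\eps$ satisfies
\[
\Big\|\min\Big(1,\frac{|f-g|}{\eps+f}\Big)\Big\|_{L^s(\mu)}\ge\frac{c_s}n,
\qquad\text{hence}\qquad
\mu\Big(|f-g|\ge\frac{c_s}{2n}\max(\eps,f)\Big)\ge\frac12\Big(\frac{c_s}n\Big)^s .
\]
\end{theorem}

The order $1/n$ in the first inequality is optimal, and the probability in the second
cannot in general exceed $1/(n+1)$; see Section~\ref{sec:sharp}.

The same construction leads to our main result, which concerns bandit convex
optimization. In round $t\le T$ an adversary picks a convex loss
$\ell_t:\cK\to[0,1]$, while a randomized player picks $x_t\in\cK$ and sees only
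$\ell_t(x_t)$. The loss $\ell_t$ may depend on $x_1,\dots,x_{t-1}$. If it never does,
the adversary is \emph{oblivious}. The minimax pseudo-regret is
\[
R^*(\cK,T)=\inf_{\text{player}}\ \sup_{\text{adversary}}\ \sup_{y\in\cK}\
\E\sum_{t=1}^T\big(\ell_t(x_t)-\ell_t(y)\big).
\]
For an oblivious adversary the inner supremum is the usual expected regret, which
\cite{BE} bounds by $Cn^{11}\log^4(T)\sqrt T$.

\begin{theorem}\label{th:main}
For all $n,T\ge1$ and every convex body $\cK\subset\R^n$,
\[
c\le\frac{R^*(\cK,T)}
{\min\big\{T,\ \sqrt n\,T^{3/4},\ n^{3/2}\sqrt{T\log(2+T/n^4)}\big\}}\le C .
\]
If $T\le cn^4/\log^2(2n)$, the lower bound holds already for oblivious adversaries.
On a Euclidean ball of diameter $1$, the lower bounds hold with $1$-Lipschitz losses.
\end{theorem}

Thus the shape of the body never affects the order of the regret, and the two
transitions occur at $T\asymp n^2$ and $T\asymp n^4$.

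The exponent $11$ of \cite{BE} was lowered to $9.5$ in \cite{BLE} and to $2.5$ in
\cite{Lat}. The closest upper bounds are
$Cn^{3/2}\sqrt{\log(en)}\log^5(nT)\sqrt T$ on every body, by Bakhtiari, Jamieson,
Lattimore and Ratliff \cite{BJLR}, and $Cn^{3/2}\log^2(nT)\sqrt T$ on the ball, by He
and Zhang \cite{HZ}. The rate $\sqrt n\,T^{3/4}$ for Lipschitz losses on the ball is
due to \cite{FKM}. Rajaraman and Han \cite{RH} proved a lower bound of that order on
the ball for $n^2\le T\le n^{10/3}$, and of order $n^{4/3}\sqrt T$ afterwards. Two
further works are reported in \cite{HZ}. One, by mt0-svg, obtains the exponent $3/2$
together with an adaptive lower bound $cn^{3/2}\sqrt T/\log n$ for $T\ge n^{10}$.
The other, by Gao and Gao, finds the order $\sqrt{T\log T}$ for $n=1$.

Theorem~\ref{th:main} has two limitations. Its upper bound is non-constructive and
concerns pseudo-regret, whereas \cite{BJLR,HZ} give efficient algorithms with
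high-probability guarantees. Also, although the upper bound holds for oblivious
adversaries at all horizons, we do not determine their exact rate when
$T>cn^4/\log^2(2n)$.

Section~\ref{sec:upper} derives the upper bound from two lemmas.
Section~\ref{sec:explore} proves these lemmas and Theorem~\ref{th:explore}, and
Section~\ref{sec:lower} contains the lower bounds.

\section{Proof of the upper bound in Theorem \ref{th:main}}\label{sec:upper}

We may assume $T>n^2$. Shrinking $\cK$ by the factor $1-1/T$ about an interior point
costs at most $1$ in regret and gives all losses a common Lipschitz constant. In this
section $\cK$ denotes the shrunken body.

\subsection{Potentials in place of entropy}

We use the Bayesian method of \cite{RVR,BDKP,BE} with a general potential, as in
\cite{LS}. Let $(Y,\ell)$ be a finitely supported random pair, consisting of a point
of $\cK$ and a loss, and let $p$ be the law of $Y$. We write $\bE$ for expectation
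over this pair and over any noisy observations of $Y$. We reserve $\E$ for the
randomness of the exploration. Put
\[
f=\bE\ell,\qquad r(x)=f(x)-\bE\ell(Y).
\]
Let $O_x$ be a bit with conditional mean $(1+\ell(x))/3$, and let $p_x$ be the
posterior of $Y$ given $O_x$. Note that $p/2\le p_x\le2p$. For a potential $\Phi$,
put $\Delta(x)=\Phi(p)-\bE\Phi(p_x)$.

\begin{lemma}\label{lem:bayes}
Let $\Phi$ be concave, with values in an interval of length $D$. Suppose that for
every $(Y,\ell)$ some probability measure $\mu$ on $\cK$ satisfies
$\int r\,d\mu\le a+\kappa\int\Delta\,d\mu$. Then $R^*\le2+aT+\kappa D$.
\end{lemma}

\begin{proof}
If $p'\ge(1-\eta)p''$, concavity gives $\Phi(p')\ge\Phi(p'')-\eta D$. So $r$ and
$\Delta$ are equicontinuous over all $(Y,\ell)$, and a fixed finite net always
contains a point with $r(x)\le a+1/T+\kappa\Delta(x)$. Restrict the player to this
net and to the feedback $O_{x_t}$. She then has finitely many pure strategies. By the
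minimax theorem it suffices to play against a known, finitely supported prior on
pairs (adversary, comparator $Y$). In each round she plays such a point for the
conditional law of $(Y,\ell_t)$, and the terms $\Delta$ telescope in expectation.
\end{proof}

\subsection{Two sources of randomness}

Let $N=n+1$ and $\hat y=(y,1)$. Let $\cC\subset\R^N$ be the open cone over
$\hat\cK=\cK\times\{1\}$, let $\cC^*$ be its dual cone, and let $\pi$ be the
last-coordinate linear form. We keep these names after linear changes of
coordinates. A convex function $g$ extends to the sublinear function
$\tilde g(t\hat y)=tg(y)$. At points of differentiability,
\begin{equation}\label{eq:euler}
\ip{\nabla\tilde g(X)}{X}=\tilde g(X),\qquad
\ip{\nabla\tilde g(X)}{u}\le\tilde g(u)\quad(u\in\overline\cC).
\end{equation}
The first source of randomness depends only on the body.

\begin{lemma}\label{lem:noise}
There is a smooth convex $\phi$ on $\cC$, with $\phi(tx)=\phi(x)-N\log t$, for which
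the following holds. For $\lambda\in\operatorname{int}\cC^*$, let $U$ have density
$e^{-48\phi(x)-\ip\lambda x-\Psi(\lambda)}$, and let $\psi=\lambda+48\nabla\phi(U)$.
\begin{enumerate}
\item[(a)] $\lambda-\psi\in\cC^*$, and $\E\nabla F(U)=\E F(U)\psi$ for Lipschitz $F$.
\item[(b)] In coordinates where $\Cov U=I$, we have $\E|\psi|^4\le18N^2$.
\item[(c)] Let $\lambda=N\pi$, and use coordinates where $\E\psi\psi^\top=I$. Then
$\E[\pi(U)\psi\psi^\top]\preceq49I$ and $|\hat y|\le CN^2$ on $\cK$. Moreover
$\hat\cK$ has nested partitions $\cQ_i$, $i\ge0$, with cells of diameter at most
$2^i\sqrt N$ and $\log|\cQ_i|\le CN2^{-4i/3}$.
\end{enumerate}
\end{lemma}

Homogeneity gives $\Psi(t\lambda)=\Psi(\lambda)-49N\log t$, and so
\begin{equation}\label{eq:hom}
\ip\lambda{\E U}=49N,\qquad(\Cov U)\lambda=\E U .
\end{equation}

The second source is a random tilt of the posterior. For a standard Gaussian
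$\xi\in\R^N$, whose law we call $\gamma$, let $e_z=\exp(\ip\xi z-|z|^2/2)$.

\begin{lemma}\label{lem:tilt}
Use the coordinates of Lemma~\ref{lem:noise}(c), and let $\Lambda\ge1$. Let $\cG$ be
generated by a possibly noisy observation of $Y$, and put
$\bar Y=\bE[\hat Y\mid\cG]$. Let $B$ be invertible and let $w\ge|B\bar Y|$ be
$\cG$-measurable. Put $z=B\bar Y/w$ and $S=N\Lambda^{-2}BB^\top$. Assume
\begin{equation}\label{eq:iso}
\bE w\le C,\qquad cI\preceq N\,\bE[wzz^\top]+S\preceq CI .
\end{equation}
Then there are independent pairs $(\xi,W_1)$ and $(b,W_2)$ in $\R^N\times[1,\infty)$,
a weight $0\le W\le W_1W_2$, and a random point $x\in\cK$, with $2\le\E W\le100$ and
$\E W_1^k\le C_k$, such that
\begin{equation}\label{eq:key}
\int r\,d\mu\le\frac{49}{\Lambda\sqrt N}
+N\,\E\bE\big[We_z\ip b{B\hat Y}(f-\ell)(x)\big].
\end{equation}
Here $\mu$ is the law of $x$ under the weight $W/\E W$. The matrix
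$\Gamma=\E[W_2bb^\top]$ satisfies
\begin{equation}\label{eq:gamma}
\tr\Gamma\le CN,\qquad B^\top\Gamma B\preceq C\Lambda^2N^{-1}I .
\end{equation}
\end{lemma}

We write $|u|_\Gamma^2=u^\top\Gamma u$. By \eqref{eq:iso} and \eqref{eq:gamma},
\begin{equation}\label{eq:zgamma}
\bE[w|z|_\Gamma^2]\le C .
\end{equation}

\subsection{Short horizons: $T\le n^4$}

Let $u_0$ be the mean of $U$ for $\lambda=N\pi$, and define
\[
\Phi(p)=\min_\lambda\big\{\ip\lambda{\bE\hat Y+u_0}+\Psi(\lambda)\big\}.
\]
Without the term $\ip\lambda{\bE\hat Y}\ge0$, the minimizer would be $N\pi$, where
that term equals $N$. Hence $D\le N$.

Take the minimizing $\lambda$, so that $\E U=\bE\hat Y+u_0$, and use coordinates with
$\Cov U=I$. Since $U$ is log-concave,
$\Psi(\lambda+u)\le\Psi(\lambda)-\ip u{\E U}+C|u|^2$ for $|u|\le c$. Observing $O_x$
moves $\bE\hat Y$ by a multiple of $d_x=\bE[\hat Y(f-\ell)(x)]$, with a centred
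coefficient of modulus in $[1/2,1]$. Optimizing over $u$ gives
\[
\Delta(x)\ge c\min(|d_x|^2,|d_x|).
\]
Let $\delta=\sqrt n\,T^{-1/4}$ and $X=\bE\hat Y+\delta U=W\hat x$. The weight $W\ge1$
is log-concave with mean $1+50\delta$, so its moments are bounded. Let $\mu$ be the
$W$-weighted law of $x$. By \eqref{eq:euler} and Lemma~\ref{lem:noise}(a),
\[
\int r\,d\mu\le50\delta+\E\bE\ip{\nabla(\tilde f-\tilde\ell)(X)}{\hat Y}
=50\delta+\delta^{-1}\E[W\ip\psi{d_x}].
\]
If $|\psi|\le\sqrt T$, then
$\ip\psi{d_x}\le|\psi|^2/\sqrt T+\sqrt T\min(|d_x|^2,|d_x|)$. Otherwise we use
$\lambda,\lambda-\psi\in\cC^*$ and \eqref{eq:hom}:
\[
\ip\psi{d_x}\le\bE|\ip\psi{\hat Y}|\le\ip{2\lambda-\psi}{\E U}
\le98N+7\sqrt N|\psi|\le C\sqrt N|\psi|^3/T .
\]
Lemma~\ref{lem:noise}(b), H\"older's inequality and $T\ge n^2$ now give
\[
\int r\,d\mu\le50\delta+\frac{CN}{\delta\sqrt T}+\frac{C\sqrt T}\delta\int\Delta\,d\mu .
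\]
By Lemma~\ref{lem:bayes}, $R^*\le C\sqrt n\,T^{3/4}$.

\subsection{Long horizons: $T\ge n^5$}

In this subsection and the next we use the coordinates of Lemma~\ref{lem:noise}(c),
and $\Lambda=2^l$ is the power of two in $[2\sqrt T/n^2,4\sqrt T/n^2)$. It suffices to
find a concave $\Phi$ and data for Lemma~\ref{lem:tilt} such that
\begin{equation}\label{eq:goal}
D\le CN\log\Lambda,\qquad
\E\bE\big[We_z\ip b{B\hat Y}(f-\ell)(x)\big]\le C\Big(\int\Delta\,d\mu\Big)^{1/2}.
\end{equation}
Indeed, \eqref{eq:key} and Lemma~\ref{lem:bayes}, optimized over $\kappa$, then give
$R^*\le CN^{3/2}\sqrt{T\log\Lambda}$.

Here we take $\bar Y=\hat Y$ and $w=|B\hat Y|$. Put $\beta=4\sqrt N$,
$\alpha=1-1/(4\beta^2)$ and $k_z(\zeta)=\exp(\beta\ip\zeta z-\beta^2|z|^2/2)$. Define
\[
\sigma=1+\bE[wk_z],\qquad
\Phi(p)=\min_B\Big\{N\int\sigma^\alpha d\gamma+\tfrac12\tr S-\log|\det B|\Big\}.
\]
This is a minimum of concave functions of $p$. Dropping the integral shows
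$\Phi\ge-N\log\Lambda$, and taking $B=N^{-2}I$ shows $\Phi\le CN\log N$. Since
$\Lambda\ge2\sqrt n$, the first part of \eqref{eq:goal} holds. Fix a minimizer $B$.

\medskip\noindent\textbf{Step 1: condition \eqref{eq:iso}.}
Along $(I+tA)B$, the derivative of $wk_z$ is
$wk_z\big(z^\top Az+\beta\ip\zeta{(I-zz^\top)Az}\big)$. Also
$\nabla\log\sigma=\beta\bar z$, where $\bar z=\bE[wk_zz]/\sigma$. After Gaussian
integration by parts in $\zeta$, stationarity reads
\[
I-S=N\alpha\int\sigma^{\alpha-1}
\Big(\bE\big[wk_z(1+\tfrac14\ip{\bar z}z)zz^\top\big]
-\tfrac14\sigma\bar z\bar z^\top\Big)d\gamma .
\]
We have $|\bar z|\le1$ and $\sigma\bar z\bar z^\top\preceq\bE[wk_zzz^\top]$. So $I-S$
lies between two positive universal multiples of $N\bE[w\chi(z)zz^\top]$, where
$\chi(z)=\int\sigma^{\alpha-1}k_z\,d\gamma$. The bounds
\begin{equation}\label{eq:sigma}
1\le\sigma^{1-\alpha}\le(1+\bE w)^{1-\alpha}e^{|\zeta|/(4\beta)}
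\end{equation}
give $c(1+\bE w)^{\alpha-1}\le\chi\le1$. Taking traces yields $\bE w\le C$. Then
$\chi\ge c$, and \eqref{eq:iso} follows.

\medskip\noindent\textbf{Step 2: the drop of the potential.}
Keep $B$ fixed and observe $O_x$. Then $\sigma$ stays in $[\sigma/2,2\sigma]$. It moves
by a multiple of $d_x=\bE[wk_z(f-\ell)(x)]$, with a centred coefficient of modulus at
least $1/2$. Since $N\alpha(1-\alpha)\ge c$,
\[
\Delta(x)\ge c\int\sigma^{\alpha-2}d_x^2\,d\gamma .
\]

\noindent\textbf{Step 3: a test function.}
Put
\[
\tau(\zeta)=\exp\Big(\frac{\ip\xi\zeta}\beta-\frac{|\xi|^2}{2\beta^2}-\frac12\Big)
\Big\langle b,\frac\zeta\beta-\frac\xi{\beta^2}\Big\rangle .
\]
For $|z|=1$ we have $\int\tau k_z\,d\gamma=e_z\ip bz$, so the expectation in
\eqref{eq:goal} equals $\E[W\int\tau d_x\,d\gamma]$. By Cauchy--Schwarz and Step~2, it
remains to show $\E[W\int\tau^2\sigma^{2-\alpha}d\gamma]\le C$. For $|z|\le1$,
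completing the square gives
\[
\int\tau^2\sigma^{1-\alpha}k_z\,d\gamma=e^{2\ip\xi z+|\xi|^2/\beta^2-1}
\int\Big\langle b,z+\frac\xi{\beta^2}+\frac u\beta\Big\rangle^2
\sigma^{1-\alpha}\Big(\beta z+\frac{2\xi}\beta+u\Big)d\gamma(u).
\]
Multiply by $W_1W_2$ and average over $(b,W_2)$, which turns $\ip b\cdot^2$ into
$|\cdot|_\Gamma^2$. By \eqref{eq:gamma}, $|\xi/\beta^2+u/\beta|_\Gamma$ has a bounded
fourth moment. The product of the other factors is bounded in $L^2$, by
\eqref{eq:sigma} and $\E e^{4|\xi|^2/\beta^2}\le C$. So the expectation is at most
$C(1+|z|_\Gamma^2)$. Since $\sigma=k_0+\bE[wk_z]$, \eqref{eq:zgamma} completes the
proof of \eqref{eq:goal}.

\subsection{The transition: $n^4\le T\le n^5$}

The previous potential can vary by $N\log N$, which is now too much. We replace it by
a multi-scale entropy. For $Q\succ0$ and $0\le j<4l$, let
$\zeta_j=\hat Y+2^jQ^{-1/2}Z_j$, with independent standard Gaussians $Z_j$. Write
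$\cQ_i(Y)$ for the cell containing $\hat Y$. Define decreasing $\sigma$-fields by
\[
\cG_j=\sigma\big(\cQ_{3l}(Y),\zeta_j,\dots,\zeta_{4l-1}\big)\quad(j<4l),\qquad
\cG_j=\sigma\big(\cQ_{j-l}(Y)\big)\quad(j\ge4l).
\]
They are trivial for large $j$. With $\mathcal I$ denoting mutual information and a
universal constant $a$ fixed below, let
\[
\Phi(p)=\min_{Q\succ0}\Big\{\sum_{j\ge0}2^j\mathcal I(Y;\cG_j)
+\Lambda^{-2}\tr Q-a\log\det Q\Big\}.
\]
This is concave and at least $-CN\log\Lambda$. For $Q=\Lambda^{-6}I$ and $j<4l$, the
Gaussian capacity bound inside a cell gives
$\mathcal I(Y;\cG_j)\le\log|\cQ_{3l}|+4^{-j}N$. By Lemma~\ref{lem:noise}(c) the whole
sum is then at most $CN$. Hence $D\le CN\log\Lambda$.

Fix a minimizer $Q$ and let $M_j=\bE\Cov(\hat Y\mid\cG_j)$, so that
$M_1\preceq4Q^{-1}$. The gradient of the information in a Gaussian channel, with
respect to its precision matrix, is half the mean posterior covariance \cite{PV}.
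Therefore, for some $\kappa_j\in[1,4/3]$,
\begin{equation}\label{eq:Q}
aQ^{-1}=\Lambda^{-2}I+\tfrac12\sum_{j<4l}\kappa_j2^{-j}M_j .
\end{equation}
Given $Y$, the bit $O_x$ is independent of $\cG_j$. Keeping $Q$ fixed and using
Pinsker's inequality,
\begin{equation}\label{eq:drop}
\Delta(x)\ge\sum_j2^j\mathcal I(O_x;\cG_j)
\ge c\sum_j2^j\,\bE\big(\bE[(f-\ell)(x)\mid\cG_j]\big)^2 .
\end{equation}

\noindent\textbf{Step 1: condition \eqref{eq:iso}.}
We use a constrained form of Lewis's position \cite{Lew}. Let
$\bar Y=\bE[\hat Y\mid\cG_1]$ and $w=(1+\bar Y^\top P\bar Y)^{1/2}$, where $P$
minimizes
\[
2N\,\bE w+N\Lambda^{-2}\tr P-\log\det P\qquad\text{over }0\prec P\preceq Q/N .
\]
Put $B=P^{1/2}$. Decreasing $P$ is always allowed, so
\begin{equation}\label{eq:P}
\bE[\bar Y\bar Y^\top/w]+\Lambda^{-2}I\preceq(NP)^{-1}.
\end{equation}
Consequently $\bE w\le2$ and $\|B\|\le\Lambda/\sqrt N$. Also
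$BQ^{-1}B\preceq I/N$, and hence $\bE|B\hat Y|\le4$. If $P\prec Q/N$, then
\eqref{eq:P} is an equality, which gives \eqref{eq:iso}. We show that this is the case.

Call an outcome \emph{good} if all the $|Z_j|$, and also $\bE[|Z_1|\mid\cG_1]$, are at
most $2\sqrt N$. By Gaussian concentration and conditional Jensen, this fails with
probability at most $Ce^{-cN}$. On a good outcome,
\begin{equation}\label{eq:good}
|B(\zeta_j-\hat Y)|\le2^{j+1},\qquad|B(\bar Y-\hat Y)|\le8 .
\end{equation}
Estimate $\hat Y$ by $\zeta_j$ when $|B\zeta_j|>3\cdot2^j$, and by $0$ otherwise. On a
good outcome the first case forces $|B\hat Y|\ge2^j$, an event independent of $Z_j$.
The second case forces $w\le14\cdot2^j$. The error matrix of any estimator dominates
$M_j$, so
\[
M_j\preceq2\bE[\bar Y\bar Y^\top1_{w\le14\cdot2^j}]+2M_1
+4^j\,\mathbf P(|B\hat Y|\ge2^j)\,Q^{-1}+CN^Ce^{-cN}(Q^{-1}+I).
\]
Here we used that $|\hat Y|$ and $\Lambda$ are polynomially bounded in $N$. Sum with
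weights $2^{-j}$ and apply \eqref{eq:Q} and \eqref{eq:P}. This gives
$aQ^{-1}\preceq C_1(NP)^{-1}+C_1Q^{-1}$, with $C_1$ independent of $a$. Choosing
$a=3C_1$ gives $P\preceq Q/(2N)$.

\medskip\noindent\textbf{Step 2: a test function.}
Since $Z_0$ is independent of $(Y,\ell,\cG_1)$, we may replace $e_z\ip b{B\hat Y}$ in
\eqref{eq:goal} by the $\cG_0$-measurable variable $\tau_0=e_z\ip b{B\zeta_0}$. Let
$\tau_j=\bE[\tau_0\mid\cG_j]$. Write $\tau_0-\bE\tau_0=\sum_j(\tau_j-\tau_{j+1})$ and
recall that $\bE(f-\ell)=0$. By \eqref{eq:drop} and Cauchy--Schwarz, it suffices to
prove
\begin{equation}\label{eq:chain}
\sum_{j\ge0}2^{-j}\,\E\bE[W(\tau_j-\tau_{j+1})^2]\le C .
\end{equation}
Put $v=B\bar Y$, so that $\tau_1=e_z\ip bv$. The term $j=0$ is at most
$C\tr(\Gamma B(Q^{-1}+M_1)B)\le C$.

For $j\ge1$, let $(v',z')$ be a conditionally independent copy of $(v,z)$ given
$\cG_j$. We have $\E W_1(e_z-e_{z'})^2\le C|z-z'|^2$ and
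$|z-z'|\le2\min(1,|v-v'|/w)$. Bounding the increment by the conditional variance of
$\tau_1$ gives
\begin{equation}\label{eq:two}
\E\bE[W(\tau_{j}-\tau_{j-1})^2]\le
C\,\bE|v-v'|_\Gamma^2+C\,\bE\big[|z|_\Gamma^2\min(w,|v-v'|)^2\big]\qquad(j\ge2).
\end{equation}
For $j<4l$, \eqref{eq:good} gives $|v-v'|\le C2^j$ when both copies are good. The other
outcomes contribute at most $CN^Ce^{-cN}\le C$. For $j\ge4l$, both posterior means lie
in the convex hull of one cell. By \eqref{eq:gamma} we then have
$|v-v'|+|v-v'|_\Gamma\le C2^j$.

Now use $\sum_j2^{-j}\min(t,2^j)^2\le Ct$. With weights $2^{-j}$, the last terms in
\eqref{eq:two} sum to at most $C+C\bE[w|z|_\Gamma^2]\le C$. By \eqref{eq:Q}, the first
terms with $j<4l$ sum to at most $C\tr(\Gamma BQ^{-1}B)\le C$. Those with $j\ge4l$ sum
to at most $C\bE|v|_\Gamma\le C\bE[w(1+|z|_\Gamma^2)]\le C$. This proves
\eqref{eq:chain}, and with it the upper bound in Theorem~\ref{th:main}.

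\section{Exploratory distributions for convex functions}\label{sec:explore}

\subsection{Random tilts}

Write $\partial^*u=\ip\xi u-\operatorname{div}u$, so that
$\E\ip{\nabla F}u=\E F\,\partial^*u$. Let $(P_t)$ be the Ornstein--Uhlenbeck
semigroup. We use two forms of Meyer's dimension-free inequalities
\cite[Section 1.5]{Nua}. For $1<k<\infty$, with the Hilbert--Schmidt norm on matrices,
\begin{equation}\label{eq:meyer}
\|\partial^*u\|_k\le C_k(\|u\|_k+\|Du\|_k),\qquad
\Big\|\nabla^2\!\int_0^\infty P_t(F-\E F)\,dt\Big\|_k\le C_k\|F\|_k .
\end{equation}

\begin{lemma}\label{lem:moments}
Let $q,q'$ be measures of mass at most $C$ on the unit ball of $\R^N$, and let
$S\succeq0$. Put $\cP(h)=N\int h(z)zz^\top dq$. Assume $cI\preceq\cP(1)+S\preceq CI$
and $N\int zz^\top dq'\preceq CI$. Then $M(\xi)=(\cP(e)+S)^{-1}$ satisfies, for all
$k\ge2$,
\[
\E\int\big(|Mu|^k+\|D(Mu)\|_{\rm HS}^k\big)\,dq'(u)\le C_k .
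\]
\end{lemma}

\begin{proof}
Call a random matrix $A$ \emph{moderate} if $\E\tr|A|^k\le C_kN$ for all $k$. Call a
function of $(\xi,z)$ moderate if all its moments are bounded. By H\"older's
inequality, products of moderate objects are moderate. If $A\succeq0$ is moderate,
then so is $z^\top Az$ under both $q$ and $q'$, because
$(z^\top Az)^k\le z^\top A^kz$.

A unit eigenvector $u$ of $\cP(h)$ has eigenvalue $\int hN\ip zu^2dq$. Jensen's
inequality, summed over an eigenbasis, gives $\tr|\cP(h)|^k\le C_kN\int|h|^kdq$. The
same argument for $t\mapsto t^{-k}$, with the extra weight $u^\top Su$ placed on the
value $1$, gives $\tr M^k\le C_kN(1+\int e_z^{-k}dq)$. So $M$ and $|Mz|$ are moderate.

Finally, $D(Mu)=-M\cP(h)$ with $h(z)=e_z\ip z{Mu}$. Cauchy--Schwarz gives
$\cP(h)^2\preceq C\cP(h^2)$. Hence
\[
\|D(Mu)\|_{\rm HS}^2\le C\tr\big(M\cP(h^2)M\big)=C\,u^\top M\cP(e_z^2|Mz|^2)Mu,
\]
which is moderate.
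\end{proof}

\subsection{Proof of Theorem \ref{th:explore}}

Apply the minimax theorem to the $s$-th power of the norm. It suffices to find, for
any finite list $g_1,\dots,g_m$ with repetitions allowed and $m\ge N$, a measure that
works on average over $i$. Choose interior points $y_i$ with $g_i(y_i)<-\eps$ such
that any $N$ of the $\hat y_i$ are linearly independent. By Forster's theorem
\cite{For}, there are linear coordinates in which the uniform measure $q$ on the
vectors $z_i=\hat y_i/|\hat y_i|$ has $\cP(1)=I$.

Let $F>0$ and $G_i$ be the sublinear extensions of $f+\eps$ and $g_i+\eps$. Then $G_i$
is non-increasing in the direction $z_i$. Put $X(\xi)=\int e_zz\,dq$ and $S=0$, so that
$DX=M^{-1}/N$. Let $\mu$ be the law of the point $x$ with $\hat x=X/\pi(X)$.

Let $\chi(t)=t_+/(t_++\kappa)$ and $\Theta=\chi(F(X))$, with $\kappa$ chosen so that
$\E\Theta=1/2$. Put $v=\nabla\int_0^\infty P_t(\Theta-1/2)\,dt$. Then
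$\E\ip{\nabla\Theta}v=\Var\Theta$. Since $0\le\Theta\le1$, Mehler's formula gives
\[
|v|\le\frac1{\sqrt{2\pi}}\int_0^\infty\frac{e^{-t}\,dt}{\sqrt{1-e^{-2t}}}<1 .
\]
Consider the fields $u_i=e_{z_i}(1+\ip v{z_i})Mz_i$. The vector $DX\,u_i$ is a positive
multiple of $z_i$, so $\ip{\nabla\chi(G_i(X))}{u_i}\le0$. The average of $DX\,u_i$ over
$i$ is $(X+DX\,v)/N$, and $t\chi'(t)=\chi(1-\chi)$. By \eqref{eq:euler},
\[
\frac1m\sum_i\E\big[(\chi(F(X))-\chi(G_i(X)))\,\partial^*u_i\big]
\ge\frac{\E\Theta(1-\Theta)+\Var\Theta}N=\frac1{4N}.
\]
By Lemma~\ref{lem:moments} and \eqref{eq:meyer},
$\frac1m\sum_i\E|\partial^*u_i|^k\le C_k$. Moreover
$|\chi(F)-\chi(G_i)|\le\min(1,|F-G_i|/F)$. H\"older's inequality with $k=s/(s-1)$ gives
the first assertion. The second follows because the integrand is at most $1$. \qed

\subsection{From Lemmas \ref{lem:noise} and \ref{lem:moments} to Lemma \ref{lem:tilt}}

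Let $\delta=1/(\Lambda\sqrt N)$, and take $U$ as in Lemma~\ref{lem:noise}(c),
independent of $\xi$. Put $X_1=\bE[e_z\hat Y]+\delta U$, and let $X_2$ be an
independent copy. Define
\[
X=X_1+X_2=W\hat x,\qquad W_i=1+\pi(X_i).
\]
The variable $\pi(U)$ is log-concave with mean $49$, so the weights have the stated
properties. By symmetry and \eqref{eq:euler},
\[
\int f\,d\mu\le\tfrac12\E\tilde f(X)=\E\ip{\nabla\tilde f(X)}{X_1}
\le49\delta+\E\bE\big[e_z\ip{\nabla\tilde f(X)}{\hat Y}\big].
\]
Since $\E e_z=1$, we also have
$\bE\ell(Y)\ge\E\bE[e_z\ip{\nabla\tilde\ell(X)}{\hat Y}]$. Subtracting gives
\eqref{eq:key}, provided that $b$ is a function of $X_2$ with
$\E\nabla F(X_2)=N\,\E[F(X_2)B^\top b]$ for all Lipschitz $F$.

This identity determines $b$, and we compute it in two ways. In the rest of the proof
$\xi$, $U$ and $\psi$ refer to $X_2$. Integrating by parts in $U$ alone gives
\[
B^\top b=\E[\psi\mid X_2]/(N\delta).
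\]
As $W_2$ is a function of $X_2$, conditional Jensen and Lemma~\ref{lem:noise}(c) give
the second bound in \eqref{eq:gamma}.

Next let $q$ be the law of $z$ weighted by $w$. Then $B\,D_\xi X_2=\cP(e)/N$. Split any
direction as $u=\cP(e)Mu+SMu$. Integrate by parts in $\xi$ for the first piece and in
$U$ for the second. This gives
\[
b=\E[b_0+M\psi'\mid X_2],\qquad\ip{b_0}u=\partial^*(Mu),\qquad\psi'=\sqrt NB\psi/\Lambda .
\]
The vector $\psi'$ is independent of $\xi$, and
$\E[(1+\pi(U))\psi'\psi'^\top]\preceq50S\preceq CI$. Apply Lemma~\ref{lem:moments}
with $q'$ uniform on an orthonormal basis, together with \eqref{eq:meyer}. We get
$\E|b_0|^4+\E\|M\|_{\rm HS}^4\le CN^2$. Hence $\tr\Gamma\le CN$. \qed

\subsection{Proof of Lemma \ref{lem:noise}}

We take for $\phi$ the canonical barrier of $\cC$. The following facts are due to
Cheng--Yau and Calabi; see \cite{Hil,Fox}. There is a smooth convex $\phi$, tending to
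infinity at $\partial\cC$, with $\phi(tx)=\phi(x)-N\log t$ and $\det g=e^{2\phi}$,
where $g=\nabla^2\phi$. It is a self-concordant barrier, and the metric $g$ has
non-positive Ricci curvature. In a $g$-orthonormal basis the Ricci tensor is
$\frac14\sum_{j,k}\phi_{ijk}\phi_{i'jk}-\delta_{ii'}$, so
\begin{equation}\label{eq:calabi}
\sum_{j,k}\phi_{ijk}^2\le4\qquad\text{for every }i .
\end{equation}
Dikin ellipsoids lie in the pointed cone $\cC$, so $g\succeq c_\cC|x|^{-2}I$. Hence
$\|g\|\le C_\cC e^{2\phi}|x|^{2N-2}$. Thanks to the factor $e^{-48\phi}$, all integrals
below converge and no boundary terms appear. As $-\nabla\phi\in\cC^*$, part (a)
follows. Put $H=48g(U)$, so that $\E\psi\psi^\top=\E H$.

\medskip\noindent\textbf{Step 1: concentration of the Hessian.}
We claim that an independent copy $H'$ satisfies
\begin{equation}\label{eq:HH}
\E\tr\big((H'H^{-1})^2\big)\le2N .
\end{equation}
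The tool is the Brascamp--Lieb inequality
$\Var F(U)\le\E\ip{H^{-1}\nabla F}{\nabla F}$. Applying a Poincar\'e inequality to the
Hessian of a Monge--Amp\`ere solution is an idea of Klartag and Kolesnikov \cite{KK}.
Matrix versions appear in recent work on moment measures by Chen--Klartag and by
Letwin.

The claim does not depend on coordinates. Choose those minimizing
$\E\tr(H^2+H^{-2})$, so that $\E H^2=\E H^{-2}=:A$. At a given point diagonalize $g$,
with eigenvalues $\lambda_i$, and normalize $\phi_{ijk}$ as in \eqref{eq:calabi}. For
either sign,
\[
\sum_k\lambda_k^{-1}\|\partial_kg^{\pm2}\|_{\rm HS}^2
=\sum_{i,j,k}(\lambda_i^{\pm1}+\lambda_j^{\pm1})^2(\lambda_i\lambda_j)^{\pm1}\phi_{ijk}^2
\le16\tr g^{\pm4}.
\]
Thus $V_\pm=\E\|H^{\pm2}-A\|_{\rm HS}^2$ satisfies
$V_\pm\le\frac13(V_\pm+\|A\|_{\rm HS}^2)$, that is, $V_\pm\le\frac12\|A\|_{\rm HS}^2$.
It follows that
\[
N=\E\tr(H^2H^{-2})\ge\|A\|_{\rm HS}^2-\sqrt{V_+V_-}\ge\tfrac12\|A\|_{\rm HS}^2 .
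\]
Since $\tr((H'H^{-1})^2)\le\tr(H'^2H^{-2})$, this proves \eqref{eq:HH}.

\medskip\noindent\textbf{Step 2: part (b).}
Brascamp--Lieb gives $I=\Cov U\preceq\E H^{-1}$. By \eqref{eq:HH} and Jensen,
$\E\tr H^2\le2N$. Integration by parts gives
\[
\E|\psi|^4=\E[|\psi|^2\tr H+2\psi^\top H\psi]\le3\E[|\psi|^2\tr H].
\]
So $\E|\psi|^4\le9\E(\tr H)^2\le18N^2$.

\medskip\noindent\textbf{Step 3: part (c).}
Now $\E H=I$, and \eqref{eq:HH} gives $\E\tr H^{-2}\le2N$. The variable $R=\pi(U)$ is
Gamma with shape $49N$ and rate $N$, and is independent of $U/R$. Since $H$ is
homogeneous of degree $-2$,
\[
\E[R\psi\psi^\top]=\E[RH]=\frac{\E R^{-1}}{\E R^{-2}}\,I\preceq49I .
\]
Let $\cK_0=\operatorname{conv}(0,\hat\cK)$. Take $E\subset\cK_0$ of diameter at most
$r\sqrt N$, with $r\ge1$, and fix $y_0\in E$. The function
\[
F(u)=\max_{y\in\cK_0}\Big\{\ip u{y-y_0}-\frac{|y-y_0|^2}{2r^2}\Big\}
\]
has $0\preceq\nabla^2F\preceq r^2I$. By (a), $\ip\psi y\le N$ on $\cK_0$ and
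$\E\psi=0$, so $\E F(\psi)\le N$. Put $\kappa=r^{-1/3}$. Integrating by parts in $U$
and in $\xi$,
\[
\frac d{dt}\E F(\sqrt t\,\psi+\sqrt{1-t}\,\kappa\xi)
=\tfrac12\E\tr\big((H-\kappa^2I)\nabla^2F\big)
\ge-\tfrac12r^2\kappa^6\,\E\tr H^{-2}\ge-N .
\]
Hence $\E F(\kappa\xi)\le2N$, and $\E\sup_{y\in E}\ip\xi y\le3Nr^{1/3}$. By Sudakov's
inequality, $E$ splits into at most $\exp(CNr^{-4/3})$ sets of diameter at most
$r\sqrt N/2$. For $r\ge CN^{3/4}$ this number is less than $2$, so
$\operatorname{diam}\cK_0\le CN^{5/4}$. Splitting repeatedly from the top scale yields
the partitions $\cQ_i$. \qed

\section{Lower bounds}\label{sec:lower}

Here $\E$ is expectation over all randomness, $h$ is differential entropy, and
$\mathrm B$ is the Euclidean unit ball of $\R^n$. The game is affinely invariant. By
Milman's $M$-position and the Rogers--Shephard inequality \cite{AGM}, we may assume
\[
0\in\cK,\qquad\Vol\cK=\Vol(\sqrt n\,\mathrm B),\qquad
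\Vol\cD\le C^n,\quad\text{where }\cD=\cK-\cK+\sqrt n\,\mathrm B .
\]
By the Bourgain--Milman inequality \cite{AGM}, the symmetric body
$\cU=n\cD^\circ\subset\sqrt n\,\mathrm B$ has volume at least $c^n$. We use three
known facts.
\begin{enumerate}
\item[(E)] Every random vector $V$ has $h(V)\le n\log(C\,\E\|V\|_\cD)$. This follows by
comparison with a density proportional to $e^{-t\|x\|_\cD}$.
\item[(T)] If $V,u$ are bounded with finite entropies and $\E V=0$, then some coupling
has $\E\ip Vu\ge cn\,e^{(h(V)+h(u))/n}$. This is Fathi's symmetrized Talagrand
inequality \cite{Fat}, optimized over dilations of $V$.
\item[(F)] If $\theta$ is $\kappa$-strongly log-concave, its mutual information with an
observation is at most $F/(2\kappa)$, where $F$ is the expected squared norm of the
score in $\theta$. This is the log-Sobolev inequality applied to the likelihood; see
\cite{ALPC}. The Fisher information $F$ is additive over sequential observations.
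\end{enumerate}
The losses will contain independent noise terms $\eta_t$ with density
$4\cos^2(2\pi x)$ on $[-\frac14,\frac14]$. This density has finite Fisher information.

\subsection{A well with a hidden minimum}

We take the convex hull of a well and one low point. This follows the hidden-minimizer
construction of Bakhtiari, Lattimore and Szepesv\'ari \cite{BLS}, on which the lower
bound of mt0-svg is also based.

Let $\nu_0$ be uniform on $\cU$. For a probability measure $\nu$ with
$K(\nu)=\mathrm{KL}(\nu\|\nu_0)<\infty$, write $\bar\nu$ for its mean. Define
\[
\cL(v)=\log\int e^{\ip uv}d\nu_0(u),\qquad
G_a(v)=\sup_\nu\big\{\ip{\bar\nu}v-\max\big(K(\nu),\,n+\ip{\bar\nu}a\big)\big\}.
\]
The function $G_a$ is convex and $\sqrt n$-Lipschitz. It satisfies $G_a(a)=-n$ and
$-n\le G_a\le\cL\le n\|\cdot\|_\cD$.

Call a bounded centred random vector $\vartheta$ \emph{regular} if
$h(\vartheta)\ge-C_0n$ and every $1$-Lipschitz $\varphi$ satisfies
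\begin{equation}\label{eq:subg}
\log\E e^{t(\varphi(\vartheta)-\E\varphi(\vartheta))}\le C_0(t+t^2)\qquad(t\ge0).
\end{equation}
In particular $\E|\vartheta|^2\le Cn$. The constant $C_0$ is universal and is fixed
below.

\begin{lemma}\label{lem:well}
Let $\vartheta$ be regular, $1\le\rho\le\sqrt n$, and $a=\sqrt n\,\vartheta/\rho$. For
every $v$,
\[
\E G_a(v)\ge-n+cn,\qquad\E|\nabla_aG_a(v)|^2\le C\rho^4/n,\qquad
\E(\cL(v)-G_a(v))^2\le C\rho^4 .
\]
\end{lemma}

\begin{proof}
By (T), couple $\vartheta$ with $u\sim\nu_0$ so that $\E\ip u\vartheta\le-cn$. Let
$\nu$ be uniform on $(1-\kappa)\cU+\kappa u$, where $\kappa=\eta\rho/\sqrt n$ and
$\eta\le1/4$. Then $\E\bar\nu=0$, $K(\nu)\le n/2$, and
$y:=\ip{\bar\nu}a=\eta\ip u\vartheta$. Since $\max(n/2,n+y)\le n+y+y^2/n$, we get
$\E G_a(v)\ge-n+c\eta n-C\eta^2n$. A small $\eta$ gives the first claim.

By the minimax theorem, $G_a(v)=\min_{0\le s\le1}\Xi(s)$, where
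\[
\Xi(s)=\sup_\nu\{\ip{\bar\nu}{v-sa}-(1-s)K(\nu)-sn\}
\]
is convex and $\Xi(0)=\cL(v)$. Let $s^*$ be the least minimizer. Then
$|\nabla_aG_a(v)|\le\sqrt n\,s^*$. Let $\nu_v\propto e^{\ip uv}\nu_0$, and put
$b=K(\nu_v)/n$ and $A=e^{-b}$. We have
\begin{align}
\Xi(s)-\Xi(0)&\ge s\big((b-1)n-\ip{\bar\nu_v}a\big),\label{eq:x1}\\
\Xi(s)-\Xi(0)&\ge\cL(v-sa)-\cL(v)-sn.\label{eq:x2}
\end{align}
The variable $\ip{\bar\nu_v}a$ is centred and $n$-Lipschitz in $\vartheta$. In view of
\eqref{eq:x1}, both remaining claims follow from
\begin{equation}\label{eq:sstar}
\|s^*\|_4\le C\rho^2/n .
\end{equation}

For $0<t'\le1$ let $\zeta=t'\vartheta+Z$, with $Z$ standard Gaussian, and let
$V=\E[\vartheta\mid\zeta]$. Then $\mathcal I(\vartheta;\zeta)\le Ct'^2n$. The map
$\zeta\mapsto V$ is injective, with derivative $t'\Cov(\vartheta\mid\zeta)$. Also
$\E\log\det\Cov(\vartheta\mid\zeta)\ge2h(\vartheta\mid\zeta)-Cn\ge-Cn$. Therefore
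\begin{equation}\label{eq:hV}
h(V)\ge n\log t'-Cn .
\end{equation}
Using (T), couple $-V$ with $u\sim\nu_v$, conditionally independently of $\vartheta$
given $V$. Then $-\E\ip u\vartheta\ge ct'An$ and $\mathcal I(\vartheta;u)\le Ct'^2n$.
Apply the Gibbs variational principle to the law of $u$ given $\vartheta$, with $t'$ a
small multiple of $tA$. This gives
\[
\E\cL(v-t\vartheta)-\cL(v)\ge ct^2A^2n\qquad(0\le tA\le1).
\]
Take $s=\lambda\rho^2/(nA^2)$ with $C\le\lambda\le A\sqrt n/\rho$. The right side of
\eqref{eq:x2} then has mean at least $c\lambda sn$, and is $(sn/\rho)$-Lipschitz in
$\vartheta$. By convexity of $\Xi$ and \eqref{eq:subg},
$\P(s^*>s)\le Ce^{-c\lambda^2\rho^2}$. At the largest $\lambda$ this bound is
$Ce^{-cA^2n}$, and always $s^*\le1$. Integrating gives
$\|s^*\|_8\le Ce^{2b}\rho^2/n$. If the range of $\lambda$ is empty, the same bound
follows from $s^*\le1$. Finally, \eqref{eq:x1} gives
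$\P(s^*>0)\le Ce^{-c(b-1)_+^2}$, and Cauchy--Schwarz yields \eqref{eq:sstar}.
\end{proof}

\subsection{The adaptive adversary}

The parameters are
\[
\begin{array}{llll}
T\le n^4:&m=1,&\rho=\min(\sqrt n,\,nT^{-1/4}),&\eps=c\rho/\sqrt n;\\[2pt]
T>n^4:&m=1+\lfloor\log_8(T/n^4)\rfloor,&\rho=1,&\eps=c\sqrt{n^3m/T}.
\end{array}
\]
In both cases $\eps T$ has the order claimed in Theorem~\ref{th:main}, and
\begin{equation}\label{eq:par}
\eps2^{m-1}\sqrt n/\rho\le c\le\tfrac14,\qquad T\eps^2\rho^2/(mn^2)\le c^2n .
\end{equation}
Draw $\theta$ uniformly from $\cK$. Play phases $k=0,\dots,m-1$ of $\lfloor T/m\rfloor$
rounds each, with constant losses in any remaining rounds. The adversary keeps a
\emph{record} with three kinds of entries.
\begin{itemize}
\item The player's actions and observations.
\item A signal $\theta+2^{-k}Z_k$ at the start of phase $k$, with $Z_k$ standard
Gaussian.
\item Auxiliary bits with mean $q(\theta)$, for smooth $q:\cK\to(0,\frac12]$. Before each
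round of phase $k$, bits are drawn for as long as some $q$ satisfies, given the record,
\begin{equation}\label{eq:bit}
\mathcal I(\theta;\text{bit})>4^{-k}\,\E\frac{|\nabla q|^2}{q(1-q)}+\eta_0 .
\end{equation}
\end{itemize}
Here $\eta_0>0$ is very small, and $q$ is taken from a fixed countable $C^1$-dense
family. Let $\bar\theta$ be the posterior mean given the record. Put
$\vartheta=2^k(\theta-\bar\theta)$ and $a=\sqrt n\,\vartheta/\rho$. If the posterior law
of $\vartheta$ is regular, the loss is
\[
\ell_t(x)=\frac12+\eta_t+\frac\eps n\,G_a\big(2^k\sqrt n\,(x-\bar\theta)/\rho\big).
\]
Otherwise it is $\frac12+\eta_t$. By \eqref{eq:par} the loss takes values in $[0,1]$
and is $1/(4\sqrt n)$-Lipschitz. For a ball, it is therefore $1$-Lipschitz after
rescaling to diameter $1$. By Lemma~\ref{lem:well}, a regular round has expected regret
at least $c\eps$ against $\theta$. It remains to show that each round is regular with
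probability at least $1/2$.

\medskip\noindent\textbf{Step 1: the record contains little information.}
Let $F_k$ be the Fisher information of all observations and bits up to the end of phase
$k$. By Lemma~\ref{lem:well}, one observation in phase $k$ contributes at most
$C4^k\eps^2\rho^2/n^2$. For a small enough $c$ in \eqref{eq:par}, the observations of
the phase contribute at most $4^kn$.

Given the signals $0,\dots,k$, the law of $\theta$ is $4^k$-strongly log-concave. By
(F), the rest of the record carries information at most $\frac124^{-k}F_k$. By the
chain rule and \eqref{eq:bit}, the bits of phase $k$ contribute at most $F_k/2$ to
$F_k$, and their expected number is at most $4^{-k}F_k/(2\eta_0)$. Hence
$F_k\le2F_{k-1}+2\cdot4^kn$, and so $F_k\le4^{k+1}n$. To justify finiteness, first stop
the process after a fixed number of bits and then let that number grow. This also shows
that almost surely only finitely many bits are drawn.

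So the observations and bits add at most $2n$ to the information in the signals. The
first signal carries at most $Cn$, by (E). After it the posterior covariance is at most
$I$, so the later signals add at most $kn\log2+Cn$. Therefore, in every round, the
posterior entropy of $\vartheta$ has expectation at least $-Cn$, with $C$ independent of
$C_0$.

\medskip\noindent\textbf{Step 2: the posterior is concentrated.}
Once no bit satisfies \eqref{eq:bit}, approximation gives
$\operatorname{Ent}(q)\le2\E[|\nabla_\vartheta q|^2/q]+\eta_0$ for all Lipschitz $q$
with values in $(0,\frac12]$. Let $R=2^m\operatorname{diam}\cK$, let $\varphi$ be
$1$-Lipschitz in $\vartheta$, and take $q=\frac12e^{t(\varphi-\max\varphi)}$. For
$\eta_0$ small enough,
\[
\frac d{dt}\Big(\frac1t\log\E e^{t(\varphi-\E\varphi)}\Big)
=\frac{\operatorname{Ent}(q)}{t^2\,\E q}\le3\qquad(R^{-2}\le t\le R).
\]
Use Hoeffding's lemma for $t\le R^{-2}$ and $\varphi-\E\varphi\le R$ for $t\ge R$. This
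gives \eqref{eq:subg} with right side $t+3t^2$. In particular the posterior entropy of
$\vartheta$ never exceeds $Cn$. By Step~1 and Markov's inequality, a large universal
$C_0$ makes each round regular with probability at least $1/2$.

The expected regret against $\theta$ is thus at least $c\eps T$. Fixing $\theta$ and the
adversary's randomness proves the lower bound on $R^*(\cK,T)$. \qed

\subsection{An oblivious adversary for $T\le cn^4/\log^2(2n)$}

We let the well follow the stochastic localization \cite{Eld} of $\theta$, which is again
uniform on $\cK$. Put $m=\lceil\sqrt T/n\rceil$. Let $\zeta_0=\theta+Z_0$ and
$\zeta_i=m^{-1/2}\theta+Z_i$ for $1\le i\le m$, and let
$\theta_i=\E[\theta\mid\zeta_0,\dots,\zeta_i]$. Consider a reference game with $m$ epochs
of $\lfloor T/m\rfloor$ rounds, whose loss in epoch $i$ is
\begin{equation}\label{eq:ref}
\frac12+\eta_t+\frac1{4n}\max_{u\in\cU}\ip u{x-\theta_i}
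=\frac12+\eta_t+\frac14\|x-\theta_i\|_\cD .
\end{equation}
Condition on $\zeta_0,\dots,\zeta_{i-1}$. Then $\zeta_i$ is $\frac12$-strongly
log-concave and independent of the earlier epochs. The loss is
$(mn)^{-1/2}$-Lipschitz in $\zeta_i$, because the posterior covariance of $\theta$ is at
most $I$. By (F), the epoch gives information at most $CT/(m^2n)\le Cn$ about $\zeta_i$.
The argument for \eqref{eq:hV} shows that $\theta_i$ has conditional entropy at least
$-\frac n2\log m-Cn$. By (E), $\E\|x_t-\theta_i\|_\cD\ge3\eps$, where $\eps=cm^{-1/2}$.

The actual loss restricts the maximum in \eqref{eq:ref} to those $u$ with
$\ip u{\theta-\theta_i}\le\eps n$. It is oblivious, convex and
$1/(4\sqrt n)$-Lipschitz, and its last term is at most $\eps/4$ at $x=\theta$.

In the reference game, the maximizing $u$ at $x_t$ is independent of $\theta$ given
$\zeta_0,\dots,\zeta_i$. The posterior of $\theta$ is $1$-strongly log-concave, so $u$
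violates the restriction with probability at most $e^{-\eps^2n/2}$. Our assumption on
$T$ gives $Te^{-\eps^2n/2}\le\eps$. So the two games have the same actions and suffered
losses except with probability $\eps$. The expected regret is at least $\eps/4$ in each
round of each epoch, for a total of at least $c\min(T,\sqrt n\,T^{3/4})$. This completes
the proof of Theorem~\ref{th:main}. \qed

\subsection{Sharpness of Theorem \ref{th:explore}}\label{sec:sharp}

Apply Lemma~\ref{lem:well} with $\rho=1$ and $\vartheta$ uniform on $\sqrt n\,\mathrm B$,
which is regular. On the body $n\mathrm B$ take $f=2\eps\cL/n\ge0$ and
$g=2\eps G_a/n$, so that $g(a)=-2\eps$. For every $\mu$, some $a$ has
$\|f-g\|_{L^2(\mu)}\le C\eps/n$.

For the probability, let $\lambda_0,\dots,\lambda_n$ be the barycentric coordinates of a
simplex, each reduced by $1/(n+1)$. Take $f=\max_j\lambda_j\ge0$ and
$g_i=\max_{j\ne i}\lambda_j$. The function $g_i$ equals $-1/(n+1)$ at the $i$-th vertex,
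and the sets $\{f\ne g_i\}$ are disjoint. So one of them has measure at most $1/(n+1)$.

\begin{thebibliography}{99}\small\itemsep0pt
\bibitem{ALPC} E.~Aras, K.-Y.~Lee, A.~Pananjady and T.~Courtade. A family of Bayesian
Cram\'er--Rao bounds, and inequalities for log-concave priors. ISIT, 2019.
\bibitem{AGM} S.~Artstein-Avidan, A.~Giannopoulos and V.~Milman. \emph{Asymptotic
Geometric Analysis, Part I}. AMS, 2015.
\bibitem{BJLR} A.~Bakhtiari, K.~Jamieson, T.~Lattimore and L.~Ratliff. Adversarial bandit
convex optimization with $d^{3/2}\sqrt n$ regret. arXiv:2611.33531, 2026.
\bibitem{BLS} A.~Bakhtiari, T.~Lattimore and Cs.~Szepesv\'ari. Thompson sampling for
bandit convex optimisation. COLT, 2025.
\bibitem{BDKP} S.~Bubeck, O.~Dekel, T.~Koren and Y.~Peres. Bandit convex optimization:
$\sqrt T$ regret in one dimension. COLT, 2015.
\bibitem{BE} S.~Bubeck and R.~Eldan. Multi-scale exploration of convex functions and
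bandit convex optimization. arXiv:1507.06580, 2015.
\bibitem{BLE} S.~Bubeck, Y.~T.~Lee and R.~Eldan. Kernel-based methods for bandit convex
optimization. STOC, 2017.
\bibitem{Eld} R.~Eldan. Thin shell implies spectral gap up to polylog via a stochastic
localization scheme. \emph{Geom. Funct. Anal.} 23, 2013.
\bibitem{Fat} M.~Fathi. A sharp symmetrized form of Talagrand's transport-entropy
inequality for the Gaussian measure. \emph{Electron. Commun. Probab.} 23, 2018.
\bibitem{FKM} A.~Flaxman, A.~Kalai and H.~B.~McMahan. Online convex optimization in the
bandit setting: gradient descent without a gradient. SODA, 2005.
\bibitem{For} J.~Forster. A linear lower bound on the unbounded error probabilistic
communication complexity. \emph{J. Comput. System Sci.} 65, 2002.
\bibitem{Fox} D.~Fox. A Schwarz lemma for K\"ahler affine metrics and the canonical
potential of a proper convex cone. \emph{Ann. Mat. Pura Appl.} 194, 2015.
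\bibitem{HZ} L.~He and L.~Zhang. Preprint on efficient bandit convex optimization.
arXiv:2612.04942, 2026.
\bibitem{Hil} R.~Hildebrand. Canonical barriers on convex cones. \emph{Math. Oper. Res.}
39, 2014.
\bibitem{KK} B.~Klartag and A.~Kolesnikov. Eigenvalue distribution of optimal
transportation. \emph{Anal. PDE} 8, 2015.
\bibitem{Lat} T.~Lattimore. Improved regret for zeroth-order adversarial bandit convex
optimisation. arXiv:2006.00475, 2020.
\bibitem{LS} T.~Lattimore and Cs.~Szepesv\'ari. An information-theoretic approach to
minimax regret in partial monitoring. COLT, 2019.
\bibitem{Lew} D.~Lewis. Finite dimensional subspaces of $L_p$. \emph{Studia Math.} 63,
1978.
\bibitem{Nua} D.~Nualart. \emph{The Malliavin Calculus and Related Topics}, 2nd ed.
Springer, 2006.
\bibitem{PV} D.~Palomar and S.~Verd\'u. Gradient of mutual information in linear vector
Gaussian channels. \emph{IEEE Trans. Inform. Theory} 52, 2006.
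\bibitem{RH} N.~Rajaraman and Y.~Han. The price of hidden curvature: improved lower bounds
for bandit convex optimization. arXiv:2607.18652, 2026.
\bibitem{RVR} D.~Russo and B.~Van Roy. An information-theoretic analysis of Thompson
sampling. \emph{J. Mach. Learn. Res.} 17, 2016.
\end{thebibliography}

\end{document}
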